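# Sums of two smooth numbers and the Corrádi–Kátai conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large integer $N$ is a sum of two positive integers with no prime factor above $\exp(C\sqrt{\log N}(\log\log N)^3)$. This proves Erdős's conjecture that $N^{o(1)}$ suffices; the best previous bound was $N^{0.2440\ldots+\varepsilon}$. We also prove the conjecture of Corrádi and Kátai that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. The only recent result we use is the zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Write $P^+(n)$ for the largest prime factor of $n$. Erdős conjectured that every large $N$ is a sum $n_1+n_2$ of positive integers with $P^+(n_1n_2)\le N^{o(1)}$ (see [3, Problem 334]). Balog [1] obtained every exponent above $4/(9\sqrt e)=0.2695\ldots$. Jain [8] recently lowered this to $103/(256\sqrt e)=0.2440\ldots$.

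**Theorem 1.** *There is an absolute constant $C$ such that every large $N$ has at least $N\exp(-\sqrt{\log N})$ representations $N=n_1+n_2$ in positive integers with*
$$P^+(n_1n_2)\le \exp\big(C\sqrt{\log N}\,(\log\log N)^3\big).$$

Let $\lambda$ be the Liouville function. Corrádi and Kátai [4] conjectured in 1969 that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. Mangerel [12] proved that this sum has modulus less than $N-1$ for large $N$. Under GRH he also proved that the sign pattern $(-1,-1)$ occurs for all large even $N$ [13]. Krishnamoorthy [9] showed that the conjecture holds if the normalized sum has a limit.

**Theorem 2.** *For all $N\ge 3$,*
$$\sum_{1\le n<N}\lambda(n)\lambda(N-n)\ll N(\log N)^{-1/10}.$$

It follows that each of the four patterns $(\lambda(n),\lambda(N-n))$ occurs $(1/4+o(1))N$ times.

### The zero-free input

All our theorems depend on the following result.

**Theorem Z** (OpenAI [15]). *No Dirichlet $L$-function has a zero with $\operatorname{Re}s>11/12$.*

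The first paper in [15] gives $7/8$ in place of $11/12$. The statement also follows from the Lean-formalized proof of GRH described in [2]. These sources are recent preprints, and we use Theorem Z as a black box. A reader who prefers may treat it as a hypothesis. To our knowledge, neither conjecture was known even under GRH.

Some input of this kind is unavoidable. If $N\equiv3\pmod 4$ is prime, then one of $n_1,n_2$ is a quadratic non-residue. So Erdős's conjecture implies Vinogradov's least non-residue conjecture for these primes.

### Method and credit

In outline, our proof of Theorem 1 resembles the scheme of Sun and Zhao [19]. They show that, for almost all $n$, a microscopic family of shifts $n-z^2$ contains a sum of two squares. They count with a weight supported on the target set, localize by Green's $W$-trick, bound the variance, and apply Chebyshev's inequality.

We consider the family $N-pm$, where $p$ runs over primes of size $N^{o(1)}$. We average over $m$ and keep $N$ fixed. The family contains a smooth number for almost all $m$, and the exceptions are so rare that $m$ can itself be taken smooth. An almost-all theorem thus gives a result for every $N$.

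Sun and Zhao use Hooley's weight, and their variance bound comes from known correlations of $r_2$. We need a different weight and a new variance bound, Theorem 3.

Its proof uses dilation by primes, as in Tao [20], Helfgott–Radziwiłł [6] and Pilatte [17]. Padding with many auxiliary primes appears in OpenAI's work (see [16] and the accounts in [10, 22]) and in [7, 10, 11, 22]. Those papers treat fixed shifts and save powers of a logarithm. Here the shift $N$ is as large as the variables, and we save $\exp((\log N)^{1/2-o(1)})$.

The main observation is that fixing a residue class modulo $W$ turns our graph into a random induced subgraph of a fixed graph. Its norm can then be bounded by matrix concentration, in the spirit of Rudelson–Vershynin [18].

## 2. Tools and the variance estimate

Throughout, $N$ is large, $L=\log N$, the letters $p,\ell$ denote primes, $\mathbb T=\mathbb R/\mathbb Z$ and $e(\theta)=e^{2\pi i\theta}$. For finitely supported $\gamma:\mathbb Z\to\mathbb C$, put
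$$\|\gamma\|_{AP}=\sup_I\Big|\sum_{n\in I}\gamma(n)\Big|,$$
where $I$ runs over finite arithmetic progressions.

By the standard arguments used under GRH [14, Ch. 13], Theorem Z gives the following bounds for characters $\chi$ modulo $q$ and $x\ge2$:
$$\sum_{p\le x}\chi(p)\ll x^{11/12}\log^2(qx)\quad(\chi\ne\chi_0),\qquad \sum_{n\le x}\lambda(n)\chi(n)\ll_\varepsilon x^{11/12}(qx)^\varepsilon. \tag{1}$$
The second bound, complete multiplicativity and orthogonality give
$$\|\lambda1_{[1,X]}\|_{AP}\ll X^{12/13}.\tag{2}$$
We also use Vinogradov's estimate [5, Ch. 25]. If $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then
$$\sum_{P<p\le2P}e(p\alpha)\ll\big(Pq^{-1/2}+P^{4/5}+(Pq)^{1/2}\big)\log^4P.\tag{3}$$

**Lemma 1** (matrix Chernoff bound). *Let $Y_i$ be finitely many independent positive semidefinite matrices of dimension at most $H$. Suppose $\|Y_i\|\le\Lambda$ and $\|\sum\mathbb EY_i\|\le\mu$. Then for $t>0$,*
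$$\mathbb P\Big(\Big\|\sum Y_i\Big\|>8\mu+t\Lambda\Big)\le He^{-t}.$$

This follows from Tropp [21, Theorem 1.1], which bounds the probability of exceeding $x\ge\mu$ by $H(e\mu/x)^{x/\Lambda}$.

**Lemma 2.** *Let $\gamma$ be supported on $[1,X]$ with $|\gamma|\le K$. For squarefree $V$, $F\ge1$ and $0<\delta<1$,*
$$\|\gamma1_{(\cdot,V)=1}\|_{AP}\le F\|\gamma\|_{AP}+KXF^{-\delta}\prod_{\ell\mid V}(1+\ell^{\delta-1}).$$

*Proof.* Detect coprimality by Möbius inversion over $f\mid V$. The multiples of $f$ in a progression form a progression, so each $f\le F$ contributes at most $\|\gamma\|_{AP}$. Each $f>F$ contributes at most $KX/f\le KXF^{-\delta}f^{\delta-1}$. ∎

### Setting

Let $J,k\ge1$ be integers and let $Q_1,\dots,Q_J\ge L$. Let $\mathcal Q_i\subset(Q_i,2Q_i]$ be pairwise disjoint sets of primes not dividing $N$, and let $\mathcal Q$ be their union.

Let $\mathcal D_k$ be the set of products of exactly $k$ distinct primes from each $\mathcal Q_i$. Put $\mathcal B=\mathcal D_1$ and
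$$W=\prod_{\ell\in\mathcal Q}\ell,\quad Q=2\max_i Q_i,\quad B=\prod_i Q_i,\quad\tau=\frac{|\mathcal B|}{B},\quad\Delta=(k+1)^J.$$
Each element of $\mathcal D_{k+1}$ has exactly $\Delta$ divisors in $\mathcal D_k$.

Let $\mathcal P$ be the set of primes in $(P,2P]$ not dividing $N$. We assume:

* **(H1)** $|\mathcal Q_i|\ge2Jk$ for all $i$, $\ \sum_{\ell\in\mathcal Q}1/\ell\le1$, and $\tau\Delta\ge1$.
* **(H2)** $P\ge B^{10000}$ and $\log P\ge L^{1/5}$.
* **(H3)** $(k\log B+\log P)\log P\log Q\le10^{-4}JL$.

**Theorem 3.** *Let $\beta$ be supported on the integers in $[1,N/B]$ coprime to $W$. Suppose $|\beta|\le1$ and $\|\beta\|_{AP}\le N/(BP)$. Put $g(n)=\sum_{bw=n,\ b\in\mathcal B}\beta(w)$. Then, with an absolute implied constant,*
$$S(g):=\sum_{m\in\mathbb Z}\Big|\sum_{p\in\mathcal P}g(N-pm)\Big|^2\ll NP\tau^2\,\frac{e^JL}{\sqrt{\tau\Delta}}.\tag{4}$$

We prove this in Sections 3–5, using the following consequences of the hypotheses freely:
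$$L,\ 2^J,\ \Delta,\ |\mathcal B|\le B,\qquad B<b\le 2^JB\le B^2\ \ (b\in\mathcal B),\qquad J\le\log P,\qquad P\le N.$$
Since $\tau\ge1/\Delta\ge1/B$, any error of size $O(NP/B^2)$ is acceptable in (4).

## 3. Padding and the major arcs

For $d\in\mathcal D_k$, define $g_d$ like $g$, but with the extra condition $(b,d)=1$. In any nonzero term we have $b=(n,W)$, so $|g_d|\le1$. Also $g_d$ is supported on $[1,BN]$.

The average of $g_d$ over $d\in\mathcal D_k$ is $g\prod_i(1-k/|\mathcal Q_i|)$, and the product is at least $1/2$. By convexity,
$$S(g)\le\frac4{|\mathcal D_k|}\sum_{d\in\mathcal D_k}S(g_d).\tag{5}$$

Put $u_{p,d}(x)=g_d(N-x/p)$ if $p\mid x$, and $u_{p,d}(x)=0$ otherwise. For $p\ne p'$, writing $x=pp'm$ gives
$$\langle u_{p,d},u_{p',d}\rangle=\sum_m g_d(N-p'm)\overline{g_d(N-pm)}.$$
These are the off-diagonal terms of $S(g_d)$. The diagonal terms contribute $O(BN)$.

Put $R=B^{16}$ and
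$$\mathfrak M=\{\theta\in\mathbb T:\ \|q\theta\|\le R/P\text{ for some integer }1\le q\le R\}.$$
Let $\Pi$ be the orthogonal projection on $\ell^2(\mathbb Z)$ with Fourier multiplier $1_{\mathfrak M}(\theta)$. Then $1-\Pi$ is convolution with the even function $\kappa(n)=\int_{\mathbb T\setminus\mathfrak M}e(n\theta)\,d\theta$, and $|\kappa|\le1$.

Let $\Pi_N$ act as $\Pi$ on each residue class modulo $N$. Its multiplier is $1_{\mathfrak M}(N\theta)$. Since $\langle\Pi_Nu,u\rangle\ge0$ for all $u$,
$$S(g_d)\le\Big\|\Pi_N\sum_pu_{p,d}\Big\|^2+\sum_{p\ne p'}\langle(1-\Pi_N)u_{p,d},u_{p',d}\rangle+O(BN).\tag{6}$$

**Lemma 3.** $\|\Pi_N\sum_pu_{p,d}\|^2\ll NP/R^2$.

*Proof.* Put $h(n)=g_d(N-n)$. Then $|h|\le1$ and $\|h\|_{AP}\le|\mathcal B|\|\beta\|_{AP}\le N/P$. The support of $h$ lies in an interval of length $BN$ on which $|n|\le BN$.

The Fourier transform of $\sum_pu_{p,d}$ is $\sum_{p,n}h(n)e(-pn\theta)$. If $N\theta\in\mathfrak M$, then $\theta=a/(qN)+\xi$ with $q\le R$ and $|\xi|\le R/(PN)$. It therefore suffices to fix such $q$ and $\xi$, put $N'=qN$, and prove
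$$\Big(\sum_{a\bmod N'}\Big|\sum_{p\in\mathcal P}\sum_nh(n)e(-pn\xi)e(-apn/N')\Big|^2\Big)^{1/2}\ll\frac{NP}{R^2}.\tag{7}$$
Every $p\in\mathcal P$ is coprime to $N'$.

Write $\widetilde\gamma(a)=\sum_n\gamma(n)e(-an/N')$. If $\gamma$ is supported on an interval of length $BN$, Parseval's identity gives
$$\|\widetilde\gamma\|_{\ell^2(\mathbb Z/N')}\le2BRN\|\gamma\|_\infty.\tag{8}$$

Split $(P,2P]$ into $\lceil R^5\rceil$ equal intervals $I$, with left endpoints $p_I$. Put $h_I(n)=h(n)e(-p_In\xi)$. For $p\in I$ we have $|(p-p_I)n\xi|\le B/R^4$ on the support of $h$. By (8), replacing $h(n)e(-pn\xi)$ by $h_I(n)$ in (7) costs $O(NPB^2/R^3)$, which is acceptable.

It remains to bound $\sum_I\|T_I\widetilde h_I\|$, where $T_I\psi(a)=\sum_{p\in I\cap\mathcal P}\psi(pa)$.

The group $(\mathbb Z/N')^\times$ acts unitarily on $\ell^2(\mathbb Z/N')$. On the eigenspace of a character $\chi$, the operator $T_I$ is the scalar $\sum_{p\in I}\chi(p)$. Hence, by (1) and (8),
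$$\|T_I\widetilde h_I\|\ll P^{11/12}L^2BRN+P\|\psi_I\|,$$
where $\psi_I$ is the projection of $\widetilde h_I$ onto the invariant functions.

The orbits of the action are indexed by the denominator $f$ of $a/N'$. So, with $c_f$ the Ramanujan sum,
$$\|\psi_I\|^2=\sum_{f\mid N'}\frac1{\varphi(f)}\Big|\sum_nh_I(n)c_f(n)\Big|^2.$$
Partial summation gives $\|h_I\|_{AP}\ll BRN/P$. Now use $c_f(n)=\sum_{f'\mid(f,n)}f'\mu(f/f')$, and bound the sum over multiples of $f'$ either by $\|h_I\|_{AP}$ or by $BN/f'+1$. With $\sigma_0$ the divisor function, this gives
$$\sum_nh_I(n)c_f(n)\ll\sigma_0(f)\,BRN\min(f/P,1).$$
Since $\min(x,1)^2\le x^{1/20}$, we obtain
$$\|\psi_I\|^2\ll(BRN)^2P^{-1/20}\sum_{f\mid N'}f^{-9/10}.$$
As $N'$ has $O(L)$ prime factors, the last sum is at most $\exp(O(L^{1/10}))\le P^{1/100}$. Therefore
$$\sum_I\|T_I\widetilde h_I\|\ll BR^6NP^{49/50}\le NP/R^2,$$
because $BR^8=B^{129}\le P^{1/50}$. ∎

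## 4. The graph attached to a class modulo $W$

Fix an integer $r$ and put $D(j)=(r+jN,W)$. We define a bipartite graph that depends only on $r\bmod W$.

* A *vertex* is a pair $(p,j)\in\mathcal P\times\mathbb Z$ with $D(j)\in\mathcal D_{k+1}$ and $0\le j\le2PD(j)/B$.
* A *hub* is a pair $(d,i)\in\mathcal D_k\times\mathbb Z$ with $d\mid r+iN$.
* The vertex $(p,j)$ is joined to the $\Delta$ hubs $(d,j-pd)$ with $d\mid D(j)$.

Let $A$ be the adjacency operator from functions on hubs to functions on vertices:
$$AF(p,j)=\sum_{d\in\mathcal D_k,\ d\mid D(j)}F(d,j-pd).$$

For fixed $d$, the admissible $i$ form one class modulo $d$, which we identify with $\mathbb Z$. Let $\Pi$ act on each of these copies of $\mathbb Z$. The choice of origin does not matter, since $\Pi$ commutes with translations.

Let $A_{p,a}$ consist of the rows $(p,j)$ of $A$ with $j\equiv a\pmod p$. Put $U_{p,a}=A_{p,a}(1-\Pi)$.

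**Lemma 4.** *The following bounds hold.*

(a) $\|U_{p,a}\|^2\le\Delta$.

(b) $\|U_{p,a}U_{p',a'}^*\|\le2$ *for* $p\ne p'$.

(c) $\big\|\sum_{p\in\mathcal P}\sum_{a\bmod p}U_{p,a}^*U_{p,a}\big\|\le3\tau P$.

*Proof.* (a) A hub $(d,i)$ has at most one neighbour with label $p$, namely $(p,i+pd)$. So $A_{p,a}A_{p,a}^*$ is $\Delta$ times the identity.

(b) Suppose the hub $(d,j-pd)$ of the vertex $(p,j)$ has a neighbour $(p',j')$ with $j'\equiv a'\pmod{p'}$. Then $j-pd\equiv a'\pmod{p'}$. Writing $d=D(j)/b$, this determines $b$ modulo $p'$. Since $b\le B^2<p'$, it determines $b$.

Thus the nonnegative matrix $A_{p,a}A_{p',a'}^*$ has row sums at most $1$. By symmetry the same holds for its columns, so its norm is at most $1$.

It now suffices to show that $\|\Pi A_{p,a}^*\|\le1$. On each copy of $\mathbb Z$, a function $F$ in the range of $A_{p,a}^*$ is supported on one class modulo $p$. So $|\widehat F|$ has period $1/p$. The set $\mathfrak M$ is covered by at most $5R^3$ intervals of length $1/p$, whence $\|\Pi F\|^2\le5R^3\|F\|^2/P$. Therefore $\|\Pi A_{p,a}^*\|^2\le5R^3\Delta/P\le1$.

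(c) We must show that $\|AF\|^2\le3\tau P\|F\|^2$ when $\Pi F=0$.

For $D\in\mathcal D_{k+1}$, choose $j_D$ with $D\mid r+j_DN$. For $b\in\mathcal B$ dividing $D$, put
$$f_{D,b}(x)=F(D/b,\ j_D+xD/b).$$
Its Fourier transform vanishes on $\mathfrak M$, and $\sum_{D,b}\|f_{D,b}\|^2\le|\mathcal B|\|F\|^2$. Every $j$ with $D(j)=D$ has the form $j_D+Dv$, so
$$\|AF\|^2\le\sum_D\sum_{p\in\mathcal P}\sum_{v\in\mathbb Z}\Big|\sum_{b\mid D}f_{D,b}(bv-p)\Big|^2.\tag{9}$$

Expand the square. An integer has at most $2P/B$ representations as $bv-p$. So the diagonal term for $b$ is at most $2(P/B)\|f_{D,b}\|^2$.

For $b\ne b'$, let $\Gamma=\{(\theta,\theta')\in\mathbb T^2:b\theta=b'\theta'\}$, with its Haar probability measure. Both coordinates are uniformly distributed on $\mathbb T$, and the annihilator of $\Gamma$ is $\mathbb Z(b,-b')$. Hence, with $f=f_{D,b}$ and $f'=f_{D,b'}$,
$$\sum_{p,v}f(bv-p)\overline{f'(b'v-p)}=\int_\Gamma\widehat f(\theta)\overline{\widehat{f'}(\theta')}\sum_{p\in\mathcal P}e(-p(\theta-\theta')).$$

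Only $\theta\notin\mathfrak M$ contributes. Put $\alpha=\theta-\theta'$, so that $(b'-b)\theta=b'\alpha$. By Dirichlet's theorem there are coprime $a,q$ with $q\le P/B^{14}$ and $|q\alpha-a|\le B^{14}/P$.

If $q\le B^{14}$, then $1\le q|b'-b|\le R$ and $\|q(b'-b)\theta\|\le R/P$. This contradicts $\theta\notin\mathfrak M$. So $q>B^{14}$, and (3) bounds the sum over $p$ by $O(PB^{-7}L^4+L)$, which is at most $P/B^2$.

By Cauchy–Schwarz, the $(b,b')$ term is at most $PB^{-2}\|f\|\|f'\|$ in modulus. Thus (9) is at most
$$\Big(\frac{2P}B+\frac{\Delta P}{B^2}\Big)\sum_{D,b}\|f_{D,b}\|^2\le3\tau P\|F\|^2.\qquad∎$$

## 5. Sampling the graph

Call the vertex $(p,j)$ *present* if $p\mid r+jN$. This means $j\equiv a_p\pmod p$, where $a_p\equiv-rN^{-1}$. Write $U_p=U_{p,a_p}$.

Let $M_r$ be the Hermitian matrix on the present vertices whose $(p,p')$ block is $U_pU_{p'}^*$ for $p\ne p'$, and zero for $p=p'$.

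We can describe all the matrices $M_r$ at once. Consider the triples $z=(p,j,D)$ with $p\in\mathcal P$, $D\in\mathcal D_{k+1}$ and $0\le j\le2PD/B$. Since $|\mathcal D_{k+1}|\le B^{k+1}$ and $D\le B^{2k+2}$, their number is at most
$$H:=P^3B^{3k}.$$
Define a matrix on these triples, independent of $r$, by
$$\mathcal K(z,z')=1_{p\ne p'}\sum_{\substack{d\in\mathcal D_k\\ d\mid(D,D',j-j')}}\kappa\Big(\frac{j-j'}d-p+p'\Big).$$
Then $M_r$ is the restriction of $\mathcal K$ to the triples satisfying
$$p\mid r+jN,\qquad(r+jN,W)=D.\tag{10}$$
Choosing $d$, $D'/d$, $p'$ and $j'$ in turn shows that
$$\sum_{z'}|\mathcal K(z,z')|\le\Delta|\mathcal B|P(2PB+1)\le P^3.\tag{11}$$

Put $\nu=\lceil2(\log H)/J\rceil$, so that $\nu\le3(\log H)/J$. By (H3),
$$H\le N,\qquad\nu\log P\log Q\le9\cdot10^{-4}L.\tag{12}$$

**Lemma 5.** *Let $r$ be uniform modulo $W\prod_{p\in\mathcal P}p$. There is $T\ll L\sqrt{\tau\Delta}$ such that $\mathbb E\|M_r\|^{2\nu}+1\le T^{2\nu}$.*

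*Proof.* Condition on $r\bmod W$. The graph is now fixed, and the $a_p$ are independent and uniform. By Lemma 4(c),
$$\Big\|\sum_p\mathbb EU_p^*U_p\Big\|\le\mu:=3\tau.$$

Fix a partition $\mathcal P=\mathcal P_1\sqcup\mathcal P_2$. Let $V_i$ be the operator obtained by stacking the $U_p$ with $p\in\mathcal P_i$. We apply Lemma 1 in three ways, each with $t=10L$ and on a space of dimension at most $H$.

First apply it to $\sum_{p'\in\mathcal P_2}U_{p'}^*U_{p'}$, on the range of $(1-\Pi)A^*$. By Lemma 4(a), this gives
$$\|V_2\|^2\le8\mu+t\Delta.$$
Next, for each $p\in\mathcal P_1$ and $a\bmod p$, apply it to $\sum_{p'\in\mathcal P_2}U_{p,a}U_{p'}^*U_{p'}U_{p,a}^*$. By Lemma 4(a) and (b), this gives
$$\|U_{p,a}V_2^*\|^2\le8\mu\Delta+4t.$$
Finally, condition on a value of $V_2$ satisfying all these bounds, and apply it to $\sum_{p\in\mathcal P_1}V_2U_p^*U_pV_2^*$. This gives
$$\|V_1V_2^*\|^2\le T_0^2:=8\mu(8\mu+t\Delta)+t(8\mu\Delta+4t)\ll L^2\tau\Delta.$$

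The total failure probability is at most $(2+2P^2)He^{-t}\le1/N$. In all cases $\|V_1V_2^*\|\le P\Delta\le P^2$, and $P^{4\nu}\le N$ by (12). Hence $\mathbb E\|V_1V_2^*\|^{2\nu}\le T_0^{2\nu}+1$.

A uniformly random partition separates two given primes with probability $1/2$. So $M_r$ is twice the average, over partitions, of the Hermitian matrix with off-diagonal blocks $V_1V_2^*$ and $V_2V_1^*$. By convexity, $\mathbb E\|M_r\|^{2\nu}\le4^\nu(T_0^{2\nu}+1)$. Take $T=4T_0$. ∎

We now pass from a complete period to the interval $0\le r<N$.

**Lemma 6.** *We have $\|M_r\|\le e^JT$ for all but at most $N/H^3$ integers $r\in[0,N)$.*

*Proof.* Expand
$$\operatorname{tr}M_r^{2\nu}=\sum_\gamma c(\gamma)1_{E_\gamma}(r).$$
Here $\gamma$ runs over closed walks of $2\nu$ triples, $c(\gamma)$ is the product of the entries of $\mathcal K$ along $\gamma$, and $E_\gamma$ is the event that every triple of $\gamma$ satisfies (10). By (11), $\sum_\gamma|c(\gamma)|\le HP^{6\nu}$.

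A nonempty event $E_\gamma$ consists of two conditions. First, $r$ lies in one class modulo the product of the primes occurring in $\gamma$. Second, $r$ avoids at most $2\nu$ classes modulo each remaining $\ell\in\mathcal Q$.

Let $\omega(r)$ count the remaining $\ell$ at which the second condition fails, and put $s=\lfloor L/(4\log Q)\rfloor$. Bonferroni's inequality gives
$$\Big|1_{\omega=0}-\sum_{i<s}(-1)^i\binom\omega i\Big|\le\binom\omega s.$$
On the class given by the first condition, $\binom\omega i$ is a sum of at most $(2\nu|\mathcal Q|)^i$ indicators of residue classes. The frequency of any residue class in $[0,N)$ is within $1/N$ of its density. By (H1), the mean of $\binom\omega s$ over a complete period is at most $(2\nu)^s/s!$.

So the frequency of $E_\gamma$ in $[0,N)$ differs from its density by at most
$$\frac{(1+2\nu|\mathcal Q|)^s}N+\frac{2(2\nu)^s}{s!}\le N^{-1/2}+2e^{-s}\le P^{-6\nu}.$$
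Here we used $1+2\nu|\mathcal Q|\le Q^2$ and $\nu\log P\le s/200$, which follow from (12) and $Q\ge 2L$.

Lemma 5 now gives
$$\frac1N\sum_{0\le r<N}\|M_r\|^{2\nu}\le\mathbb E\operatorname{tr}M_r^{2\nu}+H\le HT^{2\nu}.$$
Since $e^{2\nu J}\ge H^4$, Markov's inequality finishes the proof. ∎

*Proof of Theorem 3.* For $0\le r<N$, define a function on the present vertices by
$$G_r(p,j)=\beta\Big(\frac{r+jN}{pD(j)}\Big).$$
The equation $r+jN=pDw$ matches the nonzero entries of all the $G_r$ bijectively with the triples $(p,D,w)\in\mathcal P\times\mathcal D_{k+1}\times\operatorname{supp}\beta$. Indeed, $(pDw,W)=D$ and $0<pDw\le2PDN/B$. Hence
$$\sum_r\|G_r\|^2\le P|\mathcal D_{k+1}|\frac NB\le|\mathcal D_k|\frac{NP\tau}\Delta.\tag{13}$$

Let $G_{r,p}$ be the part of $G_r$ with label $p$, extended by zero to all vertices. At a hub $(d,i)$, write $r+iN=-dx$. The only possible neighbour with label $p$ has $r+jN=d(pN-x)$. This equals $pdbw$ exactly when $x=p(N-bw)$. Therefore
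$$A^*G_{r,p}(d,i)=u_{p,d}(x).$$

For fixed $r$ and $d$, the variable $x$ runs through the class $-rd^{-1}\bmod N$, in steps of $-N$. As $r$ varies, each class occurs once. Since $\kappa$ is even, it follows that
$$\sum_{d\in\mathcal D_k}\sum_{p\ne p'}\langle(1-\Pi_N)u_{p,d},u_{p',d}\rangle=\sum_{0\le r<N}\langle M_rG_r,G_r\rangle.$$

By (11), each exceptional $r$ in Lemma 6 contributes at most $P^3H\le H^2$. So these $r$ contribute at most $N$ in total. By (13), the other $r$ contribute at most $e^JT|\mathcal D_k|NP\tau/\Delta$. Together with (5), (6) and Lemma 3, this proves (4). ∎

## 6. Proof of Theorem 1

### Parameters

Let $c>0$ be a small absolute constant, and put
$$J=\Big\lfloor\frac{c\sqrt L}{(\log L)^2}\Big\rfloor,\quad k=\lceil3e^{12}J\log L\rceil,\quad Q_i=L^2,\quad B=L^{2J},\quad P=B^{10000}.$$
The interval $(L^2,2L^2]$ contains $(1+o(1))L^2/(2\log L)$ primes not dividing $N$. Choose from them disjoint sets $\mathcal Q_1,\dots,\mathcal Q_J$, each of size $\lceil L^2/(3J\log L)\rceil$.

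Then $\tau\Delta\ge e^{12J}$ and $\sum_{\ell\in\mathcal Q}1/\ell=o(1)$, and (H1) and (H2) hold. The left side of (H3) is $O(J^3(\log L)^4)=O(c^2JL)$, so (H3) holds if $c$ is small enough.

Put $u=\lfloor J/(4\log L)\rfloor$ and $y=2N^{1/u}$. Then
$$\log y\asymp\sqrt L(\log L)^3,\qquad\log P\asymp\sqrt L/\log L.$$
Call $n$ *smooth* if $P^+(n)\le y$.

### The weight

**Lemma 7.** *For $N^{1/2}\le X\le N$, there is a function $\rho_X$ supported on the smooth integers in $[1,X]$ such that*
$$0\le\rho_X\le e^{J/2},\qquad\|(\rho_X-1_{[1,X]})1_{(\cdot,W)=1}\|_{AP}\le X/P.$$

*Proof.* Put $Y=X^{1/(u+1/2)}$, so that $e^J$ and $P$ are both $Y^{o(1)}$. Let $\mathcal V$ be the set of products of $u$ distinct primes from $(Y,2Y]$. For $1\le w\le X$, define
$$\rho_X(w)=\frac1{|\mathcal V|}\sum_{v\in\mathcal V,\ v\mid w}v.$$
If $v\mid w$, then $w/v\le Y^{1/2}$. So $w$ is smooth and $v$ is unique. Since $|\mathcal V|\ge(Y/(2u\log Y))^u$, we get $\rho_X\le(4L)^u\le e^{J/2}$.

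Let $I\subset[1,X]$ be a progression. If its common difference is at most $Y$, that difference is coprime to every $v\in\mathcal V$. Then $I$ contains $|I|/v+O(1)$ multiples of $v$, so
$$\sum_{w\in I}(\rho_X(w)-1)\ll(2Y)^u=2^uXY^{-1/2}.$$
If the difference exceeds $Y$, the same sum is trivially $O(e^{J/2}X/Y)$. Thus $\|\rho_X-1_{[1,X]}\|_{AP}\le XY^{-1/3}$.

Apply Lemma 2 with $V=W$, $F=Y^{1/6}$ and $\delta=1/8$. The product there is at most $\exp(O(L^{1/4}))=Y^{o(1)}$. The resulting bound is at most $XY^{-1/50}\le X/P$. ∎

### Mean and variance

Put $X=N/B$ and
$$Z(m)=\sum_{\substack{p\in\mathcal P,\ b\in\mathcal B,\ (w,W)=1\\ pm+bw=N}}\rho_X(w).$$
Define $Z_0(m)$ in the same way, with $1_{[1,X]}$ in place of $\rho_X$. Theorem 3, applied to $\beta=e^{-J/2}(\rho_X-1_{[1,X]})1_{(\cdot,W)=1}$, gives
$$\sum_m|Z(m)-Z_0(m)|^2\ll NP\tau^2Le^{-4J}.\tag{14}$$

Let $X'=N/(4P)$, and let $\mathcal M$ be the set of $m\in[1,X']$ coprime to $W$. Fix $m\in\mathcal M$ and $b\in\mathcal B$. Whenever $b\mid N-pm$, the quotient lies in $[1,X]$. It is coprime to $W$ unless $b\ell\mid N-pm$ for some $\ell\in\mathcal Q$.

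Since $(mN,W)=1$, each of these divisibility conditions puts $p$ in a reduced class, to a modulus at most $B^3$. By (1) and orthogonality, $b$ contributes to $Z_0(m)$ at least
$$\frac{|\mathcal P|}{\varphi(b)}\Big(1-\sum_{\ell\in\mathcal Q}\frac1{\ell-1}\Big)-O(P^{11/12}L^4)\ge\frac{|\mathcal P|}{2b}.$$
Hence $Z_0(m)\ge2^{-J-1}\tau|\mathcal P|$ on $\mathcal M$. Chebyshev's inequality and (14) now give
$$\#\{m\in\mathcal M:Z(m)=0\}\ll X'L^34^Je^{-4J}\le X'e^{-2J}.$$

### Conclusion

Lemma 7 gives $\sum_{m\in\mathcal M}\rho_{X'}(m)\ge|\mathcal M|-X'/P\ge X'/2$. So $\mathcal M$ contains at least $X'e^{-J/2}/2$ smooth integers, and at least half of them have $Z(m)>0$.

Each such $m$ gives a representation $N=pm+bw$ with $p,m,b,w$ all smooth. A given first summand arises from at most $L$ values of $m$. The number of representations is therefore at least
$$\frac{Ne^{-J/2}}{16PL}\ge Ne^{-\sqrt L}.\qquad∎$$

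## 7. Proof of Theorem 2

Take $J=400$ and $k=\lceil L^{0.23}\rceil$. Let the *block* $\mathcal I_i$ be the set of primes in $(2^i,2^{i+1}]$ not dividing $N$. Call it *small* if $L^{0.1}\le i\le L^{0.21}$, and *large* if $L^{0.22}\le i\le L^{0.32}$. For these blocks,
$$|\mathcal I_i|\asymp2^i/i,\qquad\sum_{\ell\in\mathcal I_i}1/\ell=1/i+O(1/i^2).$$

Call $n<N$ *exceptional* if one of the following holds.

1. Either $n$ or $N-n$ is divisible by a product of two primes, possibly equal, from one small or large block.
2. The integer $n$ has fewer than $J$ prime factors from small blocks, counted with multiplicity.
3. The integer $N-n$ has no prime factor in a large block.

The first case covers $\ll N\sum_{i\ge L^{0.1}}i^{-2}\ll NL^{-0.1}$ integers. By the upper bound sieve, the second covers $\ll NL^{-0.11}(\log L)^J$ integers, and the third covers $\ll NL^{-0.1}$.

**Decomposing $\lambda(n)$.** Let $\mathbf i=(i_1<\dots<i_J)$ be a tuple of small indices. Use the setting of Section 2 with $\mathcal Q_j=\mathcal I_{i_j}$ and $Q_j=2^{i_j}$, and write $\tau_{\mathbf i}$ for the corresponding $\tau$. Let $W_{\mathbf i}$ be the product of all primes in small blocks of index at most $i_J$. Put
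$$\beta_{\mathbf i}=\lambda\,1_{[1,N/B]}\,1_{(\cdot,W_{\mathbf i})=1},$$
and let $g_{\mathbf i}$ be the associated function in Theorem 3.

The $g_{\mathbf i}$ have disjoint supports, because $\mathbf i$ must list the first $J$ small blocks containing a prime factor of $n$. As $J$ is even, $\sum_{\mathbf i}g_{\mathbf i}(n)=\lambda(n)$ for every non-exceptional $n$.

**Decomposing $\lambda(N-n)$.** For a large index $i$, let $W_i'$ be the product of all primes in large blocks of index at most $i$. Put
$$f_i(n')=-\sum_{pm=n',\ p\in\mathcal I_i}\lambda(m)1_{(m,W_i')=1}.$$
These functions are bounded by $1$ and have disjoint supports. For non-exceptional $n$ we have $\sum_if_i(N-n)=\lambda(N-n)$.

Combining the two decompositions gives
$$\Big|\sum_{n<N}\lambda(n)\lambda(N-n)\Big|\le\sum_{\mathbf i,i}\ \sum_{1\le m\le N/2^i}\Big|\sum_{p\in\mathcal I_i}g_{\mathbf i}(N-pm)\Big|+O(NL^{-0.1}).\tag{15}$$

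**Applying Theorem 3.** Take $P=2^i$. We have $\tau_{\mathbf i}\Delta\gg(kL^{-0.21})^J\gg L^8$ and $\log B\ll L^{0.21}$, so (H1) and (H2) hold. The left side of (H3) is $O(L^{0.44+0.32+0.21})=o(L)$, so (H3) holds too.

To check the condition on $\beta_{\mathbf i}$, apply Lemma 2 with $X=N/B$, $V=W_{\mathbf i}$, $F=X^{1/26}$ and $\delta=1/\log Q$. By (2),
$$\|\beta_{\mathbf i}\|_{AP}\ll X^{25/26}+X(\log Q)^3\exp\Big(-\frac{\log X}{26\log Q}\Big)=o(X/P).$$

By Cauchy–Schwarz and Theorem 3, the sum over $m$ in (15) is
$$\ll N\tau_{\mathbf i}L^{1/2}(\tau_{\mathbf i}\Delta)^{-1/4}\ll N\tau_{\mathbf i}L^{-3/2}.$$
Finally, $\sum_{\mathbf i}\tau_{\mathbf i}\ll(\log L)^J$, and there are at most $L^{0.32}$ large indices. So the multiple sum in (15) is $O(N/L)$, which proves Theorem 2. ∎

## References

1. A. Balog, *On additive representation of integers*, Acta Math. Hungar. 54 (1989).
2. W. D. Banks, *The Alpöge–Claude proof of the Riemann hypothesis*, arXiv:2612.09198.
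3. T. F. Bloom, *Erdős Problems*, erdosproblems.com.
4. K. Corrádi and I. Kátai, *Some problems concerning the convolutions of number-theoretical functions*, Arch. Math. 20 (1969).
5. H. Davenport, *Multiplicative Number Theory*, 3rd ed., Springer, 2000.
6. H. A. Helfgott and M. Radziwiłł, *Expansion, divisibility and parity*, arXiv:2103.06853.
7. S. D. Hughes, *Two-point Chowla and multiplicative functions at shifted primes*, arXiv:2612.15815.
8. S. Jain, *Sums of integers with small prime factors*, arXiv:2611.21136.
9. K. Krishnamoorthy, *On a conjecture of Corrádi and Kátai*, arXiv:2608.13266.
10. J. D. Lichtman, *Improved bounds for the binary Chowla conjecture*, arXiv:2611.28392.
11. G. Lü, Z. Wang and J. Wu, *On the Hardy–Littlewood–Chowla conjecture*, arXiv:2610.20242.
12. A. P. Mangerel, *On a Goldbach-type problem for the Liouville function*, Int. Math. Res. Not. (2024).
13. A. P. Mangerel, *On Shusterman's Goldbach-type problem for sign patterns of the Liouville function*, preprint, 2024.
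14. H. L. Montgomery and R. C. Vaughan, *Multiplicative Number Theory I*, Cambridge, 2007.
15. OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8* (30 September 2026), and *The Quasi-Riemann Hypothesis (alternate 11/12 proof)* (5 October 2026), github.com/openai/math.
16. OpenAI, *Ordinary two-point correlations of multiplicative functions* (24 September 2026), github.com/openai/math.
17. C. Pilatte, *Improved bounds for the two-point logarithmic Chowla conjecture*, arXiv:2310.19357.
18. M. Rudelson and R. Vershynin, *Sampling from large matrices: an approach through geometric functional analysis*, J. ACM 54 (2007).
19. Y.-C. Sun and L. Zhao, *The optimal scale in Linnik's microsquare problem for almost all integers*, arXiv:2609.13894.
20. T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).
21. J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
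22. M. N. Walsh, *Shifted convolutions of divisor functions*, arXiv:2610.40439.
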